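\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\textrm{(\theenumi)}}
\newcommand\fa{\mathfrak a}
\newcommand\fu{\mathfrak u}
\newcommand\fA{\mathfrak A}
\newcommand\cW{\mathcal W}
\newcommand\cV{\mathcal V}
\newcommand\cR{\mathcal R}
\newcommand\cH{\mathcal H}
\newcommand\dd{\,{\rm d}}
\newcommand\e{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title[Heckman--Opdam functions and the product formula]
{Heckman--Opdam functions, the product formula and the method of finite
propagation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every crystallographic root system and every nonnegative multiplicity
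function we prove that the hypergeometric functions of Heckman and Opdam,
symmetric and nonsymmetric, satisfy a product formula with signed measures of
uniformly bounded total variation. The measures are supported in the Horn
polytope. The proof is an induction on the rank. It rests on an off-diagonal
estimate for the kernel which connects a root system with a parabolic
subsystem. This estimate is derived from an on-diagonal bound and from finite
speed of propagation.

As applications we show that the trigonometric Dunkl translations are
uniformly bounded on $L^p$ for $1\le p\le\infty$, and we obtain Young's
inequality and the Kunze--Stein phenomenon for the associated convolution.
\end{abstract}

\maketitle

\section{Introduction}

Let $G/K$ be a Riemannian symmetric space of noncompact type. Its spherical
functions satisfy the product formula
$\varphi(g)\varphi(g')=\int_K\varphi(gkg')\dd k$, on which the $L^p$ theory of
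radial convolution is built.

The hypergeometric functions $F_\lambda$ of Heckman and Opdam \cite{HO} extend
the spherical functions to arbitrary root multiplicities $k\ge0$. They are
averages of the nonsymmetric functions $G_\lambda$ of Opdam \cite{Op}. The
inversion, Plancherel and Paley--Wiener theorems hold for all $k\ge0$ (see
\cite{Op,Ch,Sc} and the survey \cite{An2}). The product formula, however,
comes from a group, and for general $k$ there is none. The Paley--Wiener
theorem only gives a compactly supported distribution $\mu_{x,y}$ with
\begin{equation}\label{prod}
G_\lambda(x)\,G_\lambda(y)=\langle\mu_{x,y},G_\lambda\rangle
\end{equation}
(compare \cite{Tr}). The basic question is whether the $\mu_{x,y}$ are measures
of uniformly bounded mass. Equivalently, one asks whether the generalized
translations are uniformly bounded on $L^1$.

In rank one the answer is affirmative. This is due to Flensted-Jensen and
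Koornwinder \cite{FK} for $F_\lambda$, and to Anker, Ayadi and Sifi \cite{AAS}
for $G_\lambda$. In higher rank R\"osler \cite{Ro} obtained positive product
formulas for $F_\lambda$ along three continuous series of multiplicities of
type $BC$, and Voit \cite{Vo} treated a two-parameter family of the same type.
All these results use explicit formulas. In type $A$ the symmetrization of
$\mu_{x,y}$ describes the product of two $\beta$-matrices studied by Gorin and
Marcus \cite{GM}. Recently McSwiggen and Sahi \cite{MS} proved that
$\lambda\mapsto G_\lambda(x)$ is the Laplace transform of a positive measure.
This does not answer the question, because the passage from exponentials back
to the functions $G_\lambda$ loses derivatives. As far as we know, the question
has remained open for general root systems, even for $F_\lambda$.

The main aim of this paper is to answer it for all root systems and all
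$k\ge0$ (Theorem~\ref{main}). On the way we locate the support of $\mu_{x,y}$
(Theorem~\ref{horn}). The consequences for translation and convolution are
collected in Corollaries~\ref{young} and~\ref{ks}.

Our starting point is the wave equation method of Sikora \cite{Si}. There one
splits a multiplier into a part with compactly supported Fourier transform,
whose kernel is localized by finite propagation speed, and a small remainder.
Kernels are then estimated by the Cauchy--Schwarz inequality and an on-diagonal
$L^2$ bound. Neither positivity nor an explicit formula is needed. We apply this
scheme to a kernel built from the eigenfunctions of \emph{two} different
systems, a root system $R$ and a parabolic subsystem $P$
(Theorem~\ref{off}). This transfers each frequency piece of (\ref{prod}) from
$R$ to $P$, at the price of a weight. The weight is submultiplicative on the
Horn polytope of $P$. Finally, either the frequency pieces decay geometrically,
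or $\mu_{x,y}$ lives on finitely many hyperplanes, and then finite propagation
speed allows us to sum them.

Several other ideas are borrowed. In the rational Dunkl setting a support
theorem was combined with an on-diagonal bound by Dziuba\'nski and Hejna
\cite{DH}. The use of Paley--Wiener supports against exponential volume growth
goes back to Anker \cite{An1}. The algebraic comparison of $R$ with $P$ is
modelled on the reductions of Lusztig \cite{Lu} and of Bezrukavnikov and Etingof
\cite{BE}.

\section{Assumptions and notation}

\begin{assum}\label{as}
Let $\fa$ be a Euclidean space of dimension $n$. Let $R\subset\fa$ be a
crystallographic root system, which may be nonreduced and need not span $\fa$,
with positive system $R^+$ and Weyl group $W$. Let $k\colon R\to[0,\infty)$ be
$W$-invariant. We put $k_\alpha=0$ for $\alpha\notin R$.
\end{assum}

We write $\alpha(x)=\langle\alpha,x\rangle$, $\alpha^\vee=2\alpha/|\alpha|^2$
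and $\rho=\frac12\sum_{\alpha>0}k_\alpha\alpha$. The set of indivisible roots
is $R_0$, and $e_1,e_2,\dots$ is the basis of the span of $R$ dual to the
simple roots $\alpha_i$. The closed positive chamber is $\fa^+$, and $x^+$ is
the point of $Wx$ in $\fa^+$. We put
$$
d(x,x')=\min_{w\in W}|wx-x'|=|x^+-x'^+|,\qquad d_1=\min(1,d).
$$
The closed ball of radius $r$ about $0$ is $B_r$. For $0<h\le1$ let
$$
\omega(x)=\prod_{\alpha>0}\Big|2\sinh\frac{\alpha(x)}2\Big|^{2k_\alpha},\qquad
V(x,h)=h^n\prod_{\alpha>0}\Big(h+\Big|\sinh\frac{\alpha(x)}2\Big|\Big)^{2k_\alpha}.
$$
The spaces $L^p$ refer to the measure $\omega\dd x$. Constants may depend on
$R$ and $k$.

The Cherednik operators are
$$
T_v=\partial_v+\frac12\sum_{\alpha>0}k_\alpha\alpha(v)
\Big[\coth\frac{\alpha(x)}2\,(1-s_\alpha)-s_\alpha\Big],\qquad v\in\fa .
$$
By \cite{Op}, for $\lambda\in\fa_{\mathbf C}$ there is a unique analytic
function $G_\lambda$ with $T_vG_\lambda=\lambda(v)G_\lambda$ and
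$G_\lambda(0)=1$. It is entire in $\lambda$, and
\begin{equation}\label{type}
|G_\lambda(x)|\le|W|^{1/2}\exp\big(\max_w{\rm Re}\,\langle\lambda,wx\rangle\big),
\qquad x\in\fa .
\end{equation}
Its derivatives in $x$ grow polynomially for $\lambda\in i\fa$. It extends
holomorphically in $x$ to a fixed tube around $\fa$, and is $O(e^{C|\lambda|})$
on compact subsets of this tube. The function
$F_\lambda(x)=|W|^{-1}\sum_wG_\lambda(wx)$ is $W$-invariant in $\lambda$, and
$G_{-\rho}=F_{-\rho}=1$. We write $G(x)$ for the function
$\lambda\mapsto G_\lambda(x)$.

For a compactly supported distribution $u$ put
$\widehat u(\lambda)=\langle u,G_\lambda\rangle$. Let $PW$ be the space of
Laplace transforms $m(\lambda)=\int g(H)e^{\lambda(H)}\dd H$ with
$g\in C_c^\infty(\fa)$. We call $\supp g$ the \emph{carrier} of $m$. The
Plancherel densities on $i\fa$ are
$$
\sigma(\lambda)=c\prod_{\alpha\in R}
\frac{\Gamma(\alpha^\vee(\lambda)+k_\alpha+\frac12k_{\alpha/2})}
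{\Gamma(\alpha^\vee(\lambda)+\frac12k_{\alpha/2})},\qquad
\nu=\sigma\prod_{\alpha\in R_0^+}
\Big(1-\frac{k_\alpha+2k_{2\alpha}}{\alpha^\vee}\Big),
$$
with a normalizing constant $c>0$. If $k>0$, then by Stirling's formula
\begin{equation}\label{sig}
\sigma(\lambda)\asymp\prod_{\alpha\in R_0^+}|\alpha(\lambda)|^2
(1+|\alpha(\lambda)|)^{2k_\alpha+2k_{2\alpha}-2}.
\end{equation}
Integrals in $\lambda$ are taken over $i\fa$.

\begin{theorem}[{\cite[\S\S8, 9]{Op}; see also \cite{Ch,Sc}}]\label{pw}
The map $f\mapsto m=\widehat{f\omega}$ is a bijection of $C_c^\infty(\fa)$ onto
$PW$. Its inverse is
$f(z)=\int m(\lambda)G_\lambda(-z)\nu(\lambda)\dd\lambda$, and $\supp f$ lies
in the convex hull of the $W$-orbit of the carrier of $m$. Moreover
$$
\|f\|_{L^2}^2=c'\int\sum_{w\in W}
\Big|\int f(x)G_\lambda(wx)\omega(x)\dd x\Big|^2\sigma(\lambda)\dd\lambda .
$$
\end{theorem}

In \cite{Op} the system $R$ spans $\fa$, and the support statement concerns the
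sets $\conv(Wx)$. The form above follows by a partial Fourier transform in the
directions orthogonal to $R$ and a fine partition of unity on the carrier.

Put $\cH f(\lambda)=\int f(z)G_\lambda(-z)\omega(z)\dd z$. Theorem~\ref{pw}
gives $\langle u,f\rangle=\int\cH f\,\widehat u\,\nu$, so $\widehat u$
determines $u$. If $u$ is a measure, we write $\|\widehat u\|=\|u\|$ for its
total variation. For $f\in C_c^\infty(\fa)$ we define
\begin{equation}\label{defmu}
\tau_xf(y)=\langle\mu_{x,y},f\rangle
=\int\cH f(\lambda)\,G_\lambda(x)G_\lambda(y)\nu(\lambda)\dd\lambda .
\end{equation}
This is continuous in $(x,y)$. Fix $\Phi\in PW$ with carrier in $B_1$ and
$\Phi(0)=1$. Let $\mu^r_{x,y}$ be the measure with transform
$\Phi(r\,\cdot)G(x)G(y)$. By (\ref{type}) and Theorem~\ref{pw} it is supported
in $B_{|x|+|y|+r}$, and it tends to $\mu_{x,y}$ as $r\to0$. Hence $\mu_{x,y}$
has compact support and satisfies (\ref{prod}).

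We also need the difference equations in $\lambda$. An \emph{affine root} is a
function $a=\alpha^\vee+l$ with $\alpha\in R_0$ and $l\in\mathbf Z$. Put
$s_a\lambda=\lambda-a(\lambda)\alpha$. Let $\kappa_a=k_\alpha+2k_{2\alpha}$ for
even $l$, and $\kappa_a=k_\alpha$ for odd $l$. The reflections $s_a$ generate
the group $\widehat W$ of maps $\lambda\mapsto w\lambda+\zeta$, where $w\in W$
and $\zeta$ lies in the root lattice $Q$. This group preserves $\kappa$. The
\emph{simple} affine roots are those which are positive on the alcove
$\fA=\{0<\alpha^\vee<1 \text{ for all }\alpha\in R_0^+\}$ and vanish on one of
its walls. On functions of $\lambda$ we define
$$
u^*F=F\circ u,\qquad \Delta_a=a^{-1}(1-s_a^*),\qquad
Z_a=s_a^*-\kappa_a\Delta_a .
$$
One checks directly that
\begin{gather}
\Delta_a=(a+\kappa_a)^{-1}(1-Z_a),\qquad s_a^*=Z_a+\kappa_a\Delta_a,\label{inv}\\
\begin{split}
\Delta_a(fF)&=(s_a^*f)\Delta_aF+(\Delta_af)F,\\
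Z_a(fF)&=(s_a^*f)Z_aF-\kappa_a(\Delta_af)F.
\end{split}\label{leib}
\end{gather}
The operators $Z_a$ with $a$ simple satisfy the Coxeter relations. So there are
operators $S_u$, $u\in\widehat W$, with $S_{uv}=S_vS_u$ and $S_{s_a}=Z_a$ for
simple $a$. The intertwining relations of Cherednik (see \cite{Ch}, and
\cite{Sa} for nonreduced systems) and the uniqueness of $G_\lambda$ give
\begin{equation}\label{diff}
S_uG(x)=e^{\zeta(x)}G(w^{-1}x)\qquad\text{if }\ u\lambda=w\lambda+\zeta .
\end{equation}
Explicitly, the relations in question are
$T_vs_\alpha=s_\alpha T_{s_\alpha v}-(k_\alpha+2k_{2\alpha})\alpha(v)$ for a
simple root $\alpha$, and
$T_ve^\beta s_\beta=e^\beta s_\beta(T_{s_\beta v}+\beta(v))+k_\beta\beta(v)$
for a simple affine root $1-\beta^\vee$.

Finally, let $\fu$ be the compact Lie algebra with Cartan subalgebra $\fa$ and
roots $R_0$, with an invariant scalar product extending that of $\fa$. Let $U$
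be its adjoint group, and put
$$
\Pi(x,y)=\fa\cap(Ux+Uy).
$$
This set is compact and $W$-invariant. By Kirwan's theorem \cite{Ki} its
intersection with $\fa^+$ is convex. It is the \emph{Horn polytope}.

A \emph{parabolic subsystem} is a set $P=R\cap\xi_0^\perp$ with $\xi_0\in\fa$.
We give it the positive system $P\cap R^+$ and the restriction of $k$. The
objects attached to $(\fa,P,k)$ are written $G^P$, $\nu_P$, $V_P$, $\Pi_P$ and
so on.

\section{Main results}

\begin{theorem}\label{main}
Under Assumption~\ref{as} the distributions $\mu_{x,y}$ are measures, and
$$
\sup_{x,y\in\fa}\|\mu_{x,y}\|<\infty .
$$
For all $x,y\in\fa$ and $\lambda\in\fa_{\mathbf C}$ we have
$$
G_\lambda(x)G_\lambda(y)=\int G_\lambda\dd\mu_{x,y},\qquad
F_\lambda(x)F_\lambda(y)=\int F_\lambda\dd\bar\mu_{x,y},
$$
where $\bar\mu_{x,y}=|W|^{-2}\sum_{w,w'}\mu_{wx,w'y}$.
\end{theorem}

\begin{theorem}\label{horn}
Under Assumption~\ref{as}, $\supp\mu_{x,y}\subseteq\Pi(x,y)$ for all
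$x,y\in\fa$.
\end{theorem}

{\em Remarks.} 1. Taking $\lambda=-\rho$ we see that $\mu_{x,y}(\fa)=1$. These
measures are signed already in rank one \cite{AAS}. We make no claim about the
positivity of $\bar\mu_{x,y}$.

2. The formula for $F_\lambda$ follows from the one for $G_\lambda$. Indeed,
the transform of $\bar\mu_{x,y}$ is $F_\lambda(x)F_\lambda(y)$. It is
$W$-invariant, hence fixed by all $S_w$, $w\in W$. By (\ref{diff}) the measure
$\bar\mu_{x,y}$ is $W$-invariant.

3. For the multiplicities of a symmetric space, the inclusion
$\supp\bar\mu_{x,y}\subseteq\Pi(x,y)$ is a known property of geodesic triangles
\cite{KLM}.

4. Deleting the roots with $k_\alpha=0$ does not change $\mu_{x,y}$. It does
not enlarge $\Pi(x,y)$ either; see the end of Section~\ref{sechorn}. So
\emph{in Sections~\ref{secfin}--\ref{secmain} we assume that $k>0$}. In the
directions orthogonal to $R$ the functions $G_\lambda$ are exponentials and
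$\mu_{x,y}$ is a point mass. We may therefore also assume that \emph{$R$ spans
$\fa$}. Lemmas~\ref{lap} and~\ref{diag} do not use the last assumption, and we
shall apply them to parabolic subsystems as well.

\section{Finite speed propagation and on-diagonal bounds}\label{secfin}

Let $x,v\in\fa^+$ and $u(t)=(G_\lambda(w(x+tv)))_{w\in W}$. The equations
$T_{wv}G_\lambda=\lambda(wv)G_\lambda$ say that for $t>0$
\begin{equation}\label{ode}
u'=(D+D_0-M(t))u ,
\end{equation}
where $(Du)_w=\lambda(wv)u_w$,
$(D_0u)_w=\frac12\sum_{\alpha>0}k_\alpha\alpha(wv)u_{s_\alpha w}$, and
$$
(M(t)u)_w=\frac12\sum_{\alpha(v)>0}k_\alpha\alpha(v)
\coth\frac{\alpha(x+tv)}2\,(u_w-u_{ws_\alpha}).
$$
The matrix $M(t)$ is symmetric and nonnegative, and $\|D_0\|\le C|v|$. Since
$\coth\ge1$ on $(0,\infty)$, the off-diagonal entries of $D_0-M(t)$ are
nonnegative.

The case $x=0$ of the next lemma is the theorem of \cite{MS}. For a similar
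argument in the rational setting see \cite{JJLW}.

\begin{lemma}\label{lap}
For $x,v\in\fa^+$ and $w\in W$ we have
$G(w(x+v))=\sum_{w'}A_{w,w'}G(w'x)$, where each $A_{w,w'}$ is the Laplace
transform of a positive measure on $\conv(Wv)$ of mass at most $e^{C|v|}$.
\end{lemma}

\begin{proof}
Expand the fundamental matrix of (\ref{ode}) on $[\e,1]$ in the Dyson series
with respect to the off-diagonal part. Every term is an integral, with
nonnegative weights, of functions $\exp\lambda(\int_\e^1w(t)v\dd t)$, where
$w(t)$ is a step function. So the entries are Laplace transforms of positive
measures on $(1-\e)\conv(Wv)$. Their masses are the entries at $\lambda=0$.
These are at most $e^{C|v|}$, because $M(t)\ge0$. Now pass to a weak limit as
$\e\to0$.
\end{proof}

\begin{lemma}\label{diag}
For $x\in\fa$ and $0<h\le1$,
$$
\int_{|\lambda|\le1/h}|G_\lambda(x)|^2\sigma(\lambda)\dd\lambda\le C\,V(x,h)^{-1}.
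$$
\end{lemma}

\begin{proof}
Put $\mathbf G(z)=(G_\lambda(wz))_{w\in W}$. It suffices to estimate
$|\mathbf G(x)|$ for $x\in\fa^+$. Fix a small $\e>0$. There is $s=\e^lh$,
$0\le l\le n$, such that no $\alpha_i(x)$ lies in $(\e s,s]$. Put
$$
\bar x=x-\sum_{\alpha_i(x)\le\e s}\alpha_i(x)e_i,\qquad
X=\bar x+\{v\in\fa^+:|v|\le C_0\e s\},
$$
where $C_0=1+\sum|e_i|$. Then $x\in X$ and $\int_X\omega\ge c_\e V(x,h)$.

Consider (\ref{ode}) on the segment from $\bar x$ to $\bar x+v\in X$, with
$|\lambda|\le1/h$. Then $\|D+D_0\|\le C\e$. The roots which vanish at $\bar x$
do not contribute to $M(t)u(0)$, and the other positive roots exceed $s$ on the
segment. Hence $|M(t)u(0)|\le C\e|u(0)|$. As $M(t)\ge0$, Gronwall's inequality
gives $|u(1)-u(0)|\le C\e|u(0)|\le|u(0)|/2$ if $\e$ is small. Therefore
$$
|\mathbf G(x)|\le3\,\Big|\int_X\mathbf G\,\omega\Big|\Big/\int_X\omega .
$$
It remains to apply the Plancherel formula to the indicator of $X$.
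\end{proof}

Summing over dyadic $h$ we get, for large $M$,
\begin{equation}\label{diag1}
\int(1+|\lambda|)^{-M}|G_\lambda(x)|^2\sigma(\lambda)\dd\lambda\le C\,V(x,1)^{-1}.
\end{equation}

If $z\in\conv(Wx)+B_r$, then $\langle e_i,x^+-z^+\rangle\ge-Cr$ for all $i$.
The vector $\rho$ is a combination of the $e_i$ with positive coefficients.
Hence
\begin{equation}\label{hull}
\rho(z^+)\le\rho(x^+)-c\,d(x,z)+Cr\qquad\text{for }z\in\conv(Wx)+B_r .
\end{equation}
Note also that $V(z,1)\asymp e^{2\rho(z^+)}$, and that
\begin{equation}\label{ratio}
V(z,h)\le C(1+d_1(x,z)/h)^Ce^{2\rho(z^+-x^+)}V(x,h).
\end{equation}

The symmetry argument in the following lemma is taken from \cite{AmAS}.

\begin{lemma}\label{fsp}
The measure $\mu^r_{x,y}$ is supported in $W\supp\mu_{x,y}+B_{Cr}$. If
$|x|\ne|y|$, then $0\notin\supp\mu_{x,y}$.
\end{lemma}

\begin{proof}
Put $K_r(z',z)=\int\Phi(r\lambda)G_\lambda(z')G_\lambda(-z)\nu\dd\lambda$. Then
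$K_r(z',z)=K_r(-z,-z')$. If $K_r(z',z)\neq0$, Theorem~\ref{pw} gives both
$z\in\conv(Wz')+B_r$ and $z'\in\conv(Wz)+B_r$. By (\ref{hull}),
$d(z,z')\le Cr$. The density of $\mu^r_{x,y}$ with respect to $\omega$ is
$\langle\mu_{x,y},K_r(\cdot,z)\rangle$, and the first claim follows. This
density is symmetric in $(x,y,-z)$ and vanishes for $|z|>|x|+|y|+r$. Hence it
also vanishes for $|z|<\big||x|-|y|\big|-r$.
\end{proof}

For functions on $i\fa$ we use the Schwartz norms
$$
|g|_M=\max_{j\le M}\,\sup_\lambda\,(1+|\lambda|)^M\|D^jg(\lambda)\| .
$$
Here and below $\|D^jg\|$ is the norm of a multilinear form. The next lemma
settles the low frequencies.

\begin{lemma}\label{low}
There is $M$ such that $\|m\,G(x)G(y)\|\le C_r|m|_M$ for all $x,y\in\fa$ and
all $m\in PW$ with carrier in $B_r$.
\end{lemma}

\begin{proof}
For $H\in\fa$ write $m(\lambda)e^{\lambda(H)}=\widehat{f\omega}(\lambda)$. By
(\ref{sig}), $|\nu|\le C(1+|\lambda|)^C\sigma^{1/2}$. The Cauchy--Schwarz
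inequality and (\ref{diag1}) give $|f(z)|\omega(z)\le C|m|_Me^{\rho(z^+)}$. The
support of $f$ lies in $\conv(WH)+B_r$. So by (\ref{hull})
$$
\|f\|_{L^1}\le C_r|m|_Me^{\rho(H^+)}\le C_r|m|_M\sum_we^{\langle w\rho,H\rangle}.
$$
By Lemma~\ref{lap}, $G(x)G(y)$ is the Laplace transform of a positive measure.
Integrating in $H$ against this measure we get
$$
\|m\,G(x)G(y)\|\le C_r|m|_M\sum_wG_{w\rho}(x)G_{w\rho}(y).
$$
Finally $0\le G_{w\rho}\le|W|F_{w\rho}=|W|$.
\end{proof}

\section{Off-diagonal bounds for a pair of root systems}\label{secoff}

Fix a parabolic subsystem $P$. The case $P=R$ is allowed. Put
\begin{gather*}
\Sigma=R^+\setminus P,\qquad \gamma=\sum_{\alpha\in\Sigma}k_\alpha,\qquad
\pi=\prod_{\alpha\in\Sigma\cap R_0}\alpha^\vee,\\
\Omega_P=\{\xi\in\fa:\alpha(\xi)\ne0\ \text{ for all }\alpha\in\Sigma\}.
\end{gather*}
The polynomial $\pi$ is $W_P$-invariant. Fix a compact $W_P$-invariant set
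$E\subset\Omega_P$, and let $C^\infty_E$ be the space of smooth functions
supported in $E$. For a function $\phi$ on $\fa$ put $\phi_h(i\xi)=\phi(h\xi)$.
We shall estimate the kernel
$$
I[g](x,x')=\int g(\lambda)\,G_\lambda(x)\,G^P_\lambda(-x')\,\nu_P(\lambda)\dd\lambda .
$$
If $g\in PW$, this is the inverse $P$-transform of $g\,G(x)$. Its natural size
is
$$
\Theta_h(x,x')=h^\gamma\,V(x,h)^{-1/2}V_P(x',h)^{-1/2}.
$$

\begin{lemma}\label{basic}
There is an integer $M$ such that, for $0<h\le1$,
\begin{enumerate}
\item $|I[\phi_h]|\le C\max_{j\le M}h^j\|D^j\phi\|_\infty\,\Theta_h$ for
$\phi\in C_E^\infty$;
\item $|I[\pi g]|\le Ch^{-\gamma}|g|_M\,\Theta_h$ for every Schwartz function
$g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density $|\nu_P|$ is too large near the walls for a direct use of
Lemma~\ref{diag}, so we first symmetrize. We have
$$
\sum_{w\in W_P}S^P_wF=\sum_{w\in W_P}w^*(F\nu_P/\sigma_P).
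$$
Indeed, by (\ref{inv}) the left side is always $W_P$-invariant. So it has the
form $\sum w^*(bF)$ with a rational function $b$, and the coefficient of the
longest element identifies $b$. Consequently
$\int F\nu_P=|W_P|^{-1}\sum_w\int(S^P_wF)\sigma_P$.

Let $\mathcal C$ be the algebra of functions on $i\fa$ which are bounded
together with all derivatives. It is stable under $s_\alpha^*$ and
$\Delta_{\alpha^\vee}$. By (\ref{inv}) and (\ref{diff}), for simple $\alpha$,
\begin{equation}\label{stable}
s_\alpha^*G(x),\ \Delta_{\alpha^\vee}G(x)\in\sum_{w\in W}\mathcal C\,G(wx),
\end{equation}
with coefficients independent of $x$. By conjugation (\ref{stable}) holds for
all $\alpha\in R_0$. It holds for $G^P$ as well. Now (\ref{leib}) shows that
$I[g](x,x')$ is a finite sum of integrals
$$
\int(Lg)\,G(wx)\,G^P(-w'x')\,\sigma_P,\qquad w\in W,\quad w'\in W_P .
$$
Each $L$ is a product of operators $s_\alpha^*$ and $\Delta_{\alpha^\vee}$ with
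$\alpha\in P$, and of multiplications by elements of $\mathcal C$. Such an $L$
commutes with multiplication by $\pi$ and preserves $W_P$-invariant supports.
Moreover $|Lg(\lambda)|$ is controlled by finitely many derivatives of $g$ on
the shell $\big||\lambda'|-|\lambda|\big|\le C$.

By (\ref{sig}) we have $\sigma_P\le Ch^{2\gamma}\sigma$ on $ih^{-1}E$, and
$|\pi|^2\sigma_P\le C(1+|\lambda|)^C\sigma$ everywhere. Both claims follow from
the Cauchy--Schwarz inequality, Lemma~\ref{diag} and (\ref{diag1}). For (b) we
also use $\Theta_1\le h^{-\gamma}\Theta_h$.
\end{proof}

Let $\widetilde W_P$ be the direct product of $\widehat W_P$ and the group of
translations by vectors of $Q$ orthogonal to $P$. For such a translation $t$
put $S^P_t=t^*$. Then (\ref{diff}) holds for $G^P$ and all
$u\in\widetilde W_P$. The vectors $\zeta$ for which the translation $t_\zeta$
lies in $\widetilde W_P$ form a lattice $Q'$ of finite index in $Q$. A
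\emph{word of order} $m$ is a product of operators $u^*$, $u\in\widetilde W_P$,
and of exactly $m$ operators $\Delta_a$, where $a$ is an affine root of $P$.
Words act continuously on the space of elements of $PW$ with carrier in $B_1$.

The next lemma says that $G$ satisfies the difference equations of $P$ up to
terms of lower order.

\begin{lemma}\label{alg}
Let $\zeta\in Q'$. There is a product $q$ of factors $\alpha^\vee+c$, with
$\alpha\in\Sigma$ and $c\in\mathbf R$, such that for all $f\in PW$ and $x\in\fa$
\begin{equation}\label{exact}
S^P_{t_\zeta}\big(qf\,G(x)\big)=e^{\zeta(x)}q\,(t_\zeta^*f)\,G(x)
+\sum_je^{\zeta_j(x)}p_j\,(\cW_jf)\,G(w_jx).
\end{equation}
The sum is finite and its data do not depend on $f$ and $x$. Here $w_j\in W$,
$\zeta_j\in\conv(W\zeta)$, and $\cW_j$ is a word of order $m_j$. The
polynomials $q$ and $p_j$ are divisible by $\pi$. We have $\deg p_j\le\deg q$,
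with strict inequality if $m_j=0$.
\end{lemma}

\begin{proof}
Let $\cR$ be the set of rational functions of negative degree whose
denominators are products of factors as in the statement. It is closed under
sums, products and the action of words. We claim that
\begin{equation}\label{claim}
S^P_v\in S_v+\sum_{u\in\widehat W}\cR\,S_u\qquad\text{for }v\in\widetilde W_P .
\end{equation}

Suppose that $u=s_bu'$, where $b$ is simple and $u$ is longer than $u'$. By
(\ref{inv}),
$$
u^*=u'^*s_b^*=(1-\beta)\,u'^*Z_b+\beta\,u'^*,\qquad
\beta=\frac{\kappa_b}{b\circ u'+\kappa_b}.
$$
The wall of $b\circ u'$ separates $\fA$ from $u^{-1}\fA$. By induction,
$u^*-S_u$ is a combination of the operators $S_v$ whose coefficients are
polynomials without constant term in such functions $\beta$, one for each
separating wall.

Now let $u^{-1}\fA$ lie in the alcove $\fA_P$ of $P$, which contains $\fA$.
Then no separating wall belongs to $P$. Applying the above to $u$ and to
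$u^{-1}$ we get
\begin{equation}\label{two}
u^*\in S_u+\sum_v\cR\,S_v,\qquad
(u^{-1})^*\in S_{u^{-1}}+\sum_v(\cR\circ u^{-1})\,S_v .
\end{equation}
This proves (\ref{claim}) for the translations orthogonal to $P$.

Let $a$ be a simple affine root of $P$. Choose an alcove
$u^{-1}\fA\subset\fA_P$ with a wall in $\{a=0\}$. Then $a=b\circ u$ with $b$
simple, and $Z_a=u^*Z_b(u^{-1})^*$. For $\beta\in\cR$, (\ref{leib}) gives the
identity of operators
$$
u^*Z_b\,(\beta\circ u^{-1})=(s_a^*\beta)\,u^*Z_b-\kappa_a(\Delta_a\beta)\,u^*.
$$
Together with (\ref{two}) this proves (\ref{claim}) for $v=s_a$. The general
case follows from (\ref{leib}).

Next we check which $u$ occur in (\ref{claim}). The operator $S_u$ is a
combination of the $v^*$ with $v\le u$ in the Bruhat order. The coefficients
are rational, and that of $u^*$ is not zero. Moreover $v\le u$ implies
$v(0)\in\conv(Wu(0))$, because for $s_au<u$ the point $s_au(0)$ lies between
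$u(0)$ and $s_\alpha u(0)$. Thus the $S_u$ are linearly independent over the
rational functions, and those with $u(0)\in\conv(W\zeta)$ span the same space
as the corresponding $u^*$. The same description of $S^P_v$ shows that it lies
in this space if $v(0)\in\conv(W_P\zeta)$. For such $v$, only elements with
$u(0)\in\conv(W\zeta)$ occur in (\ref{claim}).

We now apply (\ref{leib}) along a reduced expression of $t_\zeta$ in
$\widetilde W_P$. We find that $S^P_{t_\zeta}(qfF)$ equals
$(t_\zeta^*q)(t_\zeta^*f)S^P_{t_\zeta}F$ plus a linear combination of terms
$(\cV q)(\cW f)S^P_vF$. Here $v(0)\in\conv(W_P\zeta)$, and $\cV,\cW$ are words,
independent of $q$, whose orders are not both zero. We take $F=G(x)$ and use
(\ref{claim}) and (\ref{diff}).

It remains to choose $q$. Let $q_0$ be $\pi$ times a common denominator of the
finitely many elements of $\cR$ which occur. Each $\cV$ is a combination of
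finitely many $v^*$, $v\in\widetilde W_P$, whose coefficients have denominators
prime to $q_0$. Let $q$ be, up to a constant factor, the product of
$q_0\circ v^{-1}$ over all these $v$, including $1$ and $t_\zeta$. Then $q_0$
divides $q$, $t_\zeta^*q$ and all the polynomials $\cV q$. Each $\Delta_a$ and
each factor from $\cR$ lowers the degree, and
$\deg(t_\zeta^*q-q)<\deg q$. This gives (\ref{exact}).
\end{proof}

The shifts in (\ref{exact}) are real, so they cannot be applied to a cutoff on
$i\fa$. As in \cite{Si}, we split the cutoff into a part with compactly
supported Fourier transform and a remainder. Fix $\chi_0\in C_c^\infty(B_1)$
with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_{1/2}$. For
$\psi(\xi)=\int\check\psi(H)e^{i\xi(H)}\dd H$ put
$$
\psi_h^\flat(\lambda)=\int\check\psi(H)\chi_0(hH)e^{h\lambda(H)}\dd H .
$$
This function lies in $PW$ and has carrier in $B_1$. We measure symbols by
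$$
\|\psi\|_{N,r}=\max_{j\le r}N^{-j}\|D^j\psi\|_\infty,\qquad N\ge1 .
$$
Suppose that $b$ is holomorphic and bounded on a fixed complex neighbourhood of
$E$. The Cauchy inequalities and the Leibniz rule give
\begin{equation}\label{mult}
\|b\psi\|_{N,r}\le C\sup|b|\,\|\psi\|_{N,r}\qquad
\text{for }\psi\in C^\infty_E\text{ and }N\ge Cr .
\end{equation}

\begin{lemma}\label{taylor}
Let $\cW$ be a word of order $m$. There are operators $\cW^{(l)}$, $l\ge0$, on
$C_E^\infty$ with
$\|D^j\cW^{(l)}\psi\|_\infty\le C^{l+1}\|D^{j+l+m}\psi\|_\infty$ for all $j$,
and with the following property. For every $M$ there are $C$ and $r_1$ such
that
$$
\Big|\cW\psi_h^\flat-\sum_{l<L}h^{l+m}(\cW^{(l)}\psi)_h\Big|_M
\le Ch^{-r_1}(ChN)^{L/2}\|\psi\|_{N,L+r_1}
$$
whenever $L\ge1$ and $hN\le1$. If $\cW=t_\zeta^*$, then
$\cW^{(l)}=(-i\partial_\zeta)^l/l!$.
\end{lemma}

\begin{proof}
For $a=\alpha^\vee+c$ we have
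$\Delta_aF(\lambda)=\int_0^1\partial_\alpha F(\lambda-ta(\lambda)\alpha)\dd t$.
Hence
$$
\cW F(\lambda)=\int_{[0,1]^m}D^mF(A_t\lambda+b_t)[v_t]\dd t ,
$$
where the $A_t$ are real linear contractions, and $b_t\in\fa$ and $v_t\in\fa^m$
are bounded. We put
$$
\cW^{(l)}\psi(\xi)=\frac{(-i)^{m+l}}{l!}
\int_{[0,1]^m}D^{m+l}\psi(A_t\xi)[v_t,b_t,\dots,b_t]\dd t .
$$
The bound on derivatives is clear. To see that the support stays in $E$,
multiply all translation parts and constant terms in $\cW$ by a real $\e$. This
replaces $b_t$ by $\e b_t$, and the new word maps $\psi$ to a function
supported in $E+B_{C|\e|}$. Up to a constant, $\cW^{(l)}\psi$ is the $l$-th
derivative of this function at $\e=0$.

For all $H\in\fa$ we have
$$
\Big|\chi_0(hH)e^{h\langle b_t,H\rangle}
-\sum_{l<L}\frac{(h\langle b_t,H\rangle)^l}{l!}\Big|\le C^{L+1}(h|H|)^L .
$$
Also $|\check\psi(H)|\le C|H|^{-j}\|D^j\psi\|_\infty$ for every $j$, and
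$N\le1/h$. So the derivatives of order at most $M$ of the remainder are bounded
by $Ch^{-r_1}(ChN)^L\|\psi\|_{N,L+r_1}$. This suffices on $ih^{-1}E$. Outside
this set the remainder equals $\cW\psi_h^\flat$, and
$|\cW\psi_h^\flat|_{2M}\le Ch^{-r_1}\|\psi\|_\infty$ by the continuity of
$\cW$. We take the geometric mean of the two bounds and enlarge $r_1$.
\end{proof}

\begin{theorem}\label{off}
There are constants $C$ and $r_0$ such that
$$
|I[\phi_h](x,x')|\le CN^{r_0}\|\phi\|_{N,r+r_0}
\min\Big(1,\frac{ChN}{d_1(x,x')}\Big)^{r/2}\Theta_h(x,x')
$$
for all $\phi\in C_E^\infty$, $x,x'\in\fa$, $0<h\le1$, all integers $r\ge0$ and
all $N\ge C(r+r_0)$.
\end{theorem}

\begin{proof}
Write $d_1=d_1(x,x')$ and $\theta=(C_1hN/d_1)^{1/2}$, where $C_1$ is a large
constant. By Lemma~\ref{basic}(a) we may assume that $\theta<1$. In particular
$hN\le1$. Let $M$ be as in Lemma~\ref{basic}. For $r\ge M-r_0$ let $J_r$ be the
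supremum of $|I[\phi_h](wx,x')|/\Theta_h(x,x')$ over $w\in W$ and
$\|\phi\|_{N,r+r_0}\le1$. By Lemma~\ref{basic}(a), $J_r\le C$. We claim that
for $r\ge1$
\begin{equation}\label{rec}
d_1J_r\le\sum_{e=1}^{r+r_0-M}(ChN)^eJ_{r-e}+CN^{r_0}h\,(ChN)^{r/2}.
\end{equation}

Neither $d_1$ nor $\Theta_h$ changes when $x$ is replaced by $wx$, so it is
enough to treat $w=1$. For each chamber fix a basis of $\fa$ consisting of
vectors of $Q'$ in the closure of that chamber. Take a closed chamber
containing $x$. One of its basis vectors $\zeta$ satisfies
$|\zeta(x-x')|\ge cd_1$. Hence
\begin{equation}\label{gap}
|e^{\zeta(x')}-e^{\zeta(x)}|\ge c\,d_1\,(e^{\zeta(x')}+e^{\zeta(x)}).
\end{equation}
Since $\zeta$ and $x$ lie in the same closed chamber, we also have
$e^{\zeta_j(x)}\le e^{\zeta(x)}$ in (\ref{exact}). This is what makes the
estimate uniform in $x$.

For a polynomial $p$ put $p^h(\xi)=h^{\deg p}p(i\xi/h)$. The functions $q^h$,
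$1/q^h$ and $p_j^h$ are holomorphic and uniformly bounded on a complex
neighbourhood of $E$. Put $\psi=\phi/q^h$ and $f=h^{\deg q}\psi_h^\flat$. By
(\ref{mult}), $\|\psi\|_{N,r+r_0}\le C$. Under the inverse $P$-transform
$S^P_{t_\zeta}$ becomes multiplication by $e^{\zeta(x')}$. So (\ref{exact})
gives
\begin{multline*}
e^{\zeta(x')}I[qf](x,x')-e^{\zeta(x)}I[q\,t_\zeta^*f](x,x')\\
=\sum_je^{\zeta_j(x)}I[p_j\cW_jf](w_jx,x').
\end{multline*}

We expand $f$, $t_\zeta^*f$ and $\cW_jf$ by Lemma~\ref{taylor}, with the norm
$|\cdot|_{M+\deg q}$ and with $L=r+r_2$. Here $r_2\ge2(r_1+\gamma+1)$ is a
fixed integer. We take $r_0\ge r_1+r_2+M+\max m_j$ for each of the finitely
many $\zeta$.

The leading terms on the left give
$(e^{\zeta(x')}-e^{\zeta(x)})I[\phi_h](x,x')$. Every other term of the
expansions is $I[\tilde\phi_h](w_jx,x')$ or $I[\tilde\phi_h](x,x')$, times an
exponential not larger than $e^{\zeta(x)}$. Here $\tilde\phi\in C_E^\infty$ and,
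by (\ref{mult}),
$$
\|\tilde\phi\|_{N,r+r_0-e}\le(ChN)^e,\qquad e=\max(1,l+m_j),
$$
where $m_j$ is read as $0$ for the terms on the left. When $l+m_j=0$, the
factor $h$ comes from $\deg p_j<\deg q$. Each value of $e$ occurs a bounded
number of times.

The remainders are multiplied by polynomials divisible by $\pi$. By
Lemma~\ref{basic}(b) their kernels are at most
$$
Ch^{-r_1-\gamma}(ChN)^{L/2}\Theta_h\le CN^{r_0}h\,(ChN)^{r/2}\Theta_h .
$$
Now (\ref{gap}) gives (\ref{rec}).

If $C_1$ is large, then $\sum_{e\ge1}(ChN/\theta)^e\le d_1/2$, $h\le d_1$ and
$(ChN)^{1/2}\le\theta$. The bound $J_r\le C_2N^{r_0}\theta^r$ holds for
$r\le0$. For large $C_2$ it follows for $r\ge1$ from (\ref{rec}) by induction.
\end{proof}

We shall mostly use Theorem~\ref{off} in the following form. Consider a family
of pairs $(h,m)$, where $0<h\le1$ and the functions $m\in PW$ have carriers in
a fixed ball. We say that the family is \emph{localized in} a compact set $E$
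if $m=\phi_h+g$ on $i\fa$, where the $\phi$ are bounded in $C_E^\infty$ and $g$
is \emph{negligible}, that is, $|g|_M=O(h^M)$ for every $M$. We say that it is
\emph{strongly localized in} $E$ if $m=\phi_h+\pi g$ with such $\phi$ and $g$.
For any bounded set of $\phi\in C_E^\infty$ the functions $\phi_h^\flat$ are
localized in $E$. If $E\subset\Omega_P$, the functions
$(-ih)^{\deg\pi}\pi\cdot(\phi/\pi)_h^\flat$ are strongly localized in $E$, with
the same $\phi$. Put
$$
\Lambda_h(x)=\prod_{\alpha\in\Sigma}
\Big(1+\frac1h\Big|\sinh\frac{\alpha(x)}2\Big|\Big)^{k_\alpha},
$$
so that $V(x,h)=h^{2\gamma}\Lambda_h(x)^2V_P(x,h)$.

\begin{lemma}\label{trans}
Let $M>0$. The following statements hold with compactly supported functions
$a_x$ and $b_{z'}$, uniformly over the family.
\begin{enumerate}
\item If $m$ is strongly localized in $E$, then
$m\,G(x)=\int G^P(x')a_x(x')\dd x'$ and
$$
\Lambda_h(x')|a_x(x')|\le Ch^{-n}(1+d(x,x')/h)^{-M}.
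$$
\item If $m$ is localized in $E$, then $m\,G^P(z')=\int G(z)b_{z'}(z)\dd z$ and
$$
|b_{z'}(z)|\le C\Lambda_h(z')\,h^{-n}(1+d(z,z')/h)^{-M}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Theorem~\ref{pw}, $a_x=I[m](x,\cdot)\,\omega_P$, and this function is
supported in $\conv(Wx)+B_C$. Theorem~\ref{off}, with $r$ and $N$ fixed, and
Lemma~\ref{basic}(b) give $|I[m]|\le C_{M'}(1+d_1/h)^{-M'}\Theta_h$ for every
$M'$. Since $\omega_P\le Ch^{-n}V_P(\cdot,h)$,
$$
\Lambda_h(x')|a_x(x')|\le Ch^{-n}(1+d_1(x,x')/h)^{-M'}
\big(V(x',h)/V(x,h)\big)^{1/2}.
$$
On the support of $a_x$ the last factor is at most
$C(1+d_1/h)^Ce^{-c\,d(x,x')}$, by (\ref{hull}) and (\ref{ratio}). This proves
(a).

(b) Here $b_{z'}(z)=I[m\nu/\nu_P](-z,-z')\,\omega(z)$, and this function is
supported in $\conv(Wz')+B_C$. The quotient $\nu/\nu_P$ is a product over
$\Sigma$. It is $\pi$ times a smooth function with polynomially bounded
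derivatives. By Stirling's formula, $h^{2\gamma}(\nu/\nu_P)(i\xi/h)$ is
holomorphic and uniformly bounded on a complex neighbourhood of $E$. As in (a)
we get
$$
|b_{z'}(z)|\le C\Lambda_h(z')\,h^{-n}(1+d_1(z,z')/h)^{-M'}
\big(V(z,h)/V(z',h)\big)^{1/2},
$$
and we conclude in the same way.
\end{proof}

\section{The Horn polytope}\label{sechorn}

The algebra $\fu_P$ is the centralizer of $\xi_0$ in $\fu$, so
$\Pi_P(x,y)\subseteq\Pi(x,y)$. Among the points of an adjoint orbit which are
nearest to a given $z\in\fa$ there is one in $\fa$. Hence
\begin{equation}\label{lip}
\Pi_P(x',y')\subseteq\Pi_P(x,y)+B_{|x-x'|+|y-y'|}.
\end{equation}

We call $(x,y)$ \emph{degenerate} if $\Pi(x,y)$ lies in a union of at most
$|W|$ affine hyperplanes. We denote by $s(x,y)$ the minimum of $1$ and of the
nonzero numbers among $|\alpha(x)|$ and $|\alpha(y)|$, $\alpha\in R$.

\begin{lemma}\label{weight}
Let $P\ne R$, $z\in\Pi_P(x',y')$ and $0<h\le1$. Then
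$$
\Lambda_h(z)\le C\Lambda_h(x')\Lambda_h(y').
$$
If $(x,y)$ is any nondegenerate pair and $c_0=\frac12\min k_\alpha$, then
$$
\Lambda_h(z)\le C\Big(\frac{h+d(x,x')+d(y,y')}{s(x,y)}\Big)^{c_0}
\Lambda_h(x')\Lambda_h(y').
$$
\end{lemma}

\begin{proof}
Put $\mathcal N(z,t)=\frac12\sum k_\alpha$, where the sum is over
$\alpha\in R\setminus P$ with $|\alpha(z)|>t$. Then
\begin{equation}\label{log}
\log\Lambda_h(z)=\frac14\sum_{\alpha\in R\setminus P}k_\alpha|\alpha(z)|
+\int_h^1\mathcal N(z,t)\frac{\dd t}t+O(1).
\end{equation}

We first derive Weyl's inequalities from hyperbolic polynomials (compare
\cite{Se}). Write $z=X+Y$ with $X\in U_Px'$ and $Y\in U_Py'$. Let $O$ be a
$W_P$-orbit in $R\setminus P$. By Chevalley's theorem
$\prod_{\alpha\in O}(t-\alpha(\cdot))$ extends to an invariant homogeneous
polynomial $p(t,\cdot)$ on $\mathbf R\times\fu_P$. It is monic in $t$ and has
only real roots. By the solution of the Lax conjecture \cite{HV,LPR}, every
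such polynomial in three variables is a determinant:
$p(t,aX+bY)=\det(t-aA-bB)$ with real symmetric matrices $A$ and $B$. The
eigenvalues of $A$, $B$ and $A+B$ are the values of the roots in $O$ at $x'$,
$y'$ and $z$. Therefore
\begin{gather}
\sum_O|\alpha(z)|\le\sum_O|\alpha(x')|+\sum_O|\alpha(y')|,\nonumber\\
\#\{|\alpha(z)|>2t\}\le\#\{|\alpha(x')|>t\}+\#\{|\alpha(y')|>t\}\label{weyl}
\end{gather}
for all $t\ge0$, where we count roots in $O$. Since $k$ is constant on $O$, the
first claim follows from (\ref{log}).

Next let $(x,y)$ be nondegenerate, $x_1\in Wx$, $y_1\in Wy$ and
$z_1\in\Pi_P(x_1,y_1)$. We show that
\begin{equation}\label{deficit}
\mathcal N(z_1,0)\le\mathcal N(x_1,0)+\mathcal N(y_1,0)-c_0 .
\end{equation}
The transversality argument is of the kind used for the faces of the Horn cone
in \cite{Re}. If (\ref{deficit}) fails, then for this triple and $t=0$ equality
holds in (\ref{weyl}) for every $O$. Write $z_1=X+Y$ as before, and let
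$\mathfrak m=\fu_P^\perp$. On $\mathfrak m$ the rank of ${\rm ad}(X+Y)$ is then
the sum of the ranks of ${\rm ad}X$ and ${\rm ad}Y$. So the images of these two
skew-symmetric maps meet only in $0$, and their kernels span $\mathfrak m$.

Let $U_X$, $U_{\xi_0}$ and $U_Y$ be the stabilizers of $X$, $\xi_0$ and $Y$.
Their Lie algebras span $\fu$, so $U_XU_{\xi_0}U_Y$ contains a neighbourhood of
the identity. For $g=g_1g_2g_3$ in this product, $X+gY$ is conjugate to
$X+g_2Y\in\fu_P$. Hence it is conjugate to a point $z_2\in\fa$ with
$\langle\xi_0,z_2\rangle=\langle\xi_0,x_1+y_1\rangle$. Thus the invariant
polynomial on $\fu$ which extends
$$
\prod_{w\in W}\big(\langle w\xi_0,\cdot\rangle-\langle\xi_0,x_1+y_1\rangle\big)
$$
vanishes at $X+gY$ for all $g$ in an open set. By analyticity it vanishes for
all $g\in U$. Since $\xi_0\ne0$, the pair $(x,y)$ is degenerate. This
contradiction proves (\ref{deficit}).

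Now choose $x_1$ and $y_1$ nearest to $x'$ and $y'$, and put
$\delta=h+d(x,x')+d(y,y')$. By (\ref{lip}) we can choose $z_1$ with
$|z-z_1|\le\delta$. For $C\delta<t<s(x,y)/2$ we have
$$
\mathcal N(z,2t)\le\mathcal N(z_1,0),\quad
\mathcal N(x_1,0)\le\mathcal N(x',t),\quad
\mathcal N(y_1,0)\le\mathcal N(y',t).
$$
In this range (\ref{deficit}) improves the inequality
$\mathcal N(z,2t)\le\mathcal N(x',t)+\mathcal N(y',t)$ by $c_0$. The second
claim follows from (\ref{log}).
\end{proof}

{\em Remark.} Let $R'$ be a $W$-invariant subset of $R$. Then
$\Pi_{R'}(x,y)\subseteq\Pi(x,y)$, as stated in Remark~4 after
Theorem~\ref{horn}. Indeed, by \cite{KLM} the set $\Pi(x,y)$ depends only on
the reflection group $W$. We may assume that $R$ is irreducible. Then the
reflections of $R'$ are none, all, those in the long roots of $R_0$, or those
in the long roots of the dual system. The long roots are the roots of a
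subalgebra containing $\fa$, and the inclusion follows.

\section{The support of $\mu_{x,y}$, proof of Theorem~\ref{horn}}

We prove Theorems~\ref{main} and~\ref{horn} together, by induction on the rank.
For $R=\emptyset$ we have $\mu_{x,y}=\delta_{x+y}$. In this section and the
next we assume that both theorems hold for all parabolic subsystems $P\ne R$.
Note that the sets $\Omega_P$ with $P\ne R$ cover $\fa\setminus\{0\}$.

\begin{proof}[Proof of Theorem~\ref{horn}]
Fix $x$, $y$ and $z_0\notin\Pi=\Pi(x,y)$. Constants in this proof may depend on
these points. Put $4\delta=\min(1,{\rm dist}(z_0,\Pi))$. We first show that
near $z_0$ the distribution $\mu_{x,y}$ is $\omega$ times a real-analytic
function.

Let $h=2^{-j}$ and $r'=\lceil\e/h\rceil$, where $\e>0$ is small. Call a family
of cutoffs \emph{tame} if $\|D^l\phi\|_\infty\le C(Cr')^l$ for $l\le r'$, with
$C$ independent of $j$ and $\e$. The Ehrenpreis cutoffs
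\cite[Theorem~1.4.2]{Ho} provide tame functions which equal $1$ on a given
compact set and are supported in a given neighbourhood of it. Products of tame
functions are tame. Suppose that $\e$ is small enough, and take $N=Cr'$. Then
for tame $\phi\in C_E^\infty$, Theorem~\ref{off} and Lemma~\ref{taylor} (for the
trivial word) give
\begin{equation}\label{exp}
|I[\phi_h](z,z')|\le Ce^{-c/h}\ \text{ if }d(z,z')\ge\delta,\qquad
|\phi_h^\flat-\phi_h|_M\le Ce^{-c/h}.
\end{equation}
Here $M$ is fixed and $z,z'$ range over a compact set. By (\ref{mult}) the
first bound also holds for $I[\phi_h\nu/\nu_P]$.

Choose $\chi^{(j)}$ equal to $1$ on $B_1$, supported in $B_2$, and tame with
$2r'$ in place of $r'$. Put $\phi^{(0)}=\chi^{(0)}$ and
$\phi^{(j)}=\chi^{(j)}-\chi^{(j-1)}(2\,\cdot)$. Then
$\mu_{x,y}=\sum_jK_j\omega$ in the sense of distributions, where
$$
K_j(z)=\int\phi^{(j)}_h\,G(x)G(y)G(-z)\,\nu .
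$$
For $j\ge1$ we split $\phi^{(j)}$ into a bounded number of tame pieces $\phi$.
Each of them is supported in a fixed compact subset of the interior of some
compact $W_P$-invariant set $E\subset\Omega_P$, $P\ne R$. Choose a tame
$\eta\in C_E^\infty$ equal to $1$ on $\supp\phi$. By (\ref{exp}), inserting the
factor $(\eta_h^\flat)^2$ changes the contribution of $\phi$ by $O(e^{-c/h})$.

Write $\eta_h^\flat G(x)=\int G^P(x')a_x(x')\dd x'$, and similarly for $y$. By
the product formula for $P$, the modified contribution is
$$
\iiint I[\phi_h\nu/\nu_P](-z,-z')\dd\mu^P_{x',y'}(z')\,
a_x(x')\,a_y(y')\dd x'\dd y' .
$$
All variables range over a fixed compact set, and the three kernels are
$O(h^{-C})$. Let $|z-z_0|\le\delta$. If $d(x,x')\ge\delta$ or
$d(y,y')\ge\delta$, then $a_x(x')$ or $a_y(y')$ is $O(e^{-c/h})$ by
(\ref{exp}). Otherwise $z'\in\Pi_P(x',y')\subseteq\Pi+B_{2\delta}$, so
$d(z,z')\ge\delta$, and the remaining kernel is $O(e^{-c/h})$. We have shown
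that
$$
|K_j(z)|\le Ce^{-c2^j}\qquad\text{for real }z\text{ with }|z-z_0|\le\delta .
$$

On a fixed complex ball around $z_0$ the function $K_j$ is holomorphic and
bounded by $Ce^{C2^j}$. Apply the two constants theorem to half-discs in the
complex lines $z+\mathbf Cv$, with $z$ and $v$ real. It gives
$|K_j|\le Ce^{-c2^j/2}$ on a smaller complex neighbourhood of $z_0$. So
$\sum K_j$ is analytic near $z_0$.

Thus $\mu_{x,y}=K\omega$ on $\fa\setminus\Pi$, with $K$ real-analytic. Let
$z\notin\Pi$. By Kirwan's theorem the set $\{t\ge0:tz\in\Pi\}$ is an interval,
possibly empty, which does not contain $1$. So the component of
$\fa\setminus\Pi$ which contains $z$ is unbounded or contains $0$. If
$|x|\ne|y|$, then $K$ vanishes near infinity and, by Lemma~\ref{fsp}, near $0$.
Hence $K=0$. The case $|x|=|y|$ follows from (\ref{lip}) and the continuity of
$\mu_{x,y}$ in $(x,y)$.
\end{proof}

\section{Product formula, proof of Theorem~\ref{main}}\label{secmain}

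\begin{lemma}\label{piece}
Let a family $(h,m)$ be localized in the annulus $\{1/2\le|\xi|\le2\}$. Then,
uniformly in $x$, $y$ and over the family,
$$
\|m\,G(x)G(y)\|\le C .
$$
If $(x,y)$ is nondegenerate, then $\|m\,G(x)G(y)\|\le C(h/s(x,y))^{c_0}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{low}, negligible elements of $PW$ with bounded carriers
contribute $O(h^M)$ for every $M$. Using a partition of unity we may therefore
assume that $m=m_1^2m_2$. Here $m_2$ is localized, and $m_1$ is strongly
localized, in a compact $W_P$-invariant set $E\subset\Omega_P$ with $P\ne R$.
By Lemma~\ref{trans}(a) and the product formula for $P$,
$$
m\,G(x)G(y)=\iiint m_2\,G^P(z')\dd\mu^P_{x',y'}(z')\,a_x(x')\,a_y(y')\dd x'\dd y'.
$$
By Lemma~\ref{trans}(b), $\|m_2G^P(z')\|\le C\Lambda_h(z')$. The measures
$\mu^P_{x',y'}$ are uniformly bounded and supported in $\Pi_P(x',y')$. So the
first part of Lemma~\ref{weight} gives
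$$
\|m\,G(x)G(y)\|\le C\int\Lambda_h|a_x|\dd x'\int\Lambda_h|a_y|\dd y'\le C .
$$
In the nondegenerate case the second part of Lemma~\ref{weight} supplies the
extra factor
$$
(h/s(x,y))^{c_0}\,(1+d(x,x')/h)^{c_0}\,(1+d(y,y')/h)^{c_0}.
$$
The last two factors are absorbed by the decay of $a_x$ and $a_y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Given $0<h_0\le1$, put
$h_j=2^{-j}h_0$ and $m_j=\chi_{h_j}^\flat-\chi_{h_{j-1}}^\flat$. The pairs
$(h_j,m_j)$ are localized in the annulus, uniformly in $h_0$, and
\begin{equation}\label{dyad}
1=\chi^\flat_{h_0}+\sum_{j\ge1}m_j .
\end{equation}
The partial sums are bounded on $i\fa$. So (\ref{dyad}) gives a decomposition
of $\mu_{x,y}$, or of $\mu^r_{x,y}$, which converges in the sense of
distributions.

\emph{Degenerate pairs.} Let $A$ be a large constant, $0<r\le1/A$ and
$h_0=Ar$. By Theorem~\ref{horn} and Lemma~\ref{fsp}, the finite measure
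$\mu^r=\mu^r_{x,y}$ is supported in the $Cr$-neighbourhood $X_r$ of at most
$|W|$ hyperplanes. Write $\mu^r=\mu'+\mu''$, where
$\widehat{\mu'}=\chi_{h_0}^\flat\widehat{\mu^r}$.

We use Lemma~\ref{trans}(b) with $P=R$. The measure with transform
$\chi^\flat_{h_0}G(z')$ has Lebesgue density at most
$Ch_0^{-n}(1+d(z,z')/h_0)^{-n-1}$. So its variation on $X_r$ is at most
$Cr/h_0$. Integrating in $z'$ we get
$$
|\mu'|(X_r)\le CA^{-1}\|\mu^r\| ,
$$
with $C$ independent of $A$. On the other hand,
$$
\widehat{\mu''}=\sum_{j\ge1}\Phi(r\,\cdot)\,m_j\,G(x)G(y).
$$
Since $\Phi$ is a Schwartz function on $i\fa$ and $r/h_j=2^j/A$, the pairs
$(h_j,2^j\Phi(r\,\cdot)m_j)$ are localized in the annulus, with bounds
depending only on $A$. By Lemma~\ref{piece}, $\|\mu''\|\le C_A$. Therefore
$$
\|\mu^r\|=|\mu^r|(X_r)\le CA^{-1}\|\mu^r\|+C_A .
$$
We fix $A\ge2C$ and let $r\to0$. Then $\mu_{x,y}$ is a measure and
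$\|\mu_{x,y}\|\le2C_A$.

\emph{Nondegenerate pairs.} We argue by induction on the number of nonzero
coordinates among $\alpha_i(x^+)$ and $\alpha_i(y^+)$. This number is at most
$2n$. Take $h_0=s=s(x,y)$. By Lemma~\ref{piece},
$$
\sum_{j\ge1}\|m_j\,G(x)G(y)\|\le C\sum_{j\ge1}2^{-c_0j}\le C .
$$
It remains to bound $\|\chi_s^\flat G(x)G(y)\|$. If $s=1$, we apply
Lemma~\ref{low}.

If $s<1$, then $s$ is one of the coordinates, say $s=\alpha_i(x^+)$. The point
$\bar x=x^+-se_i$ lies in $\fa^+$ and has fewer nonzero coordinates than $x^+$.
By the induction hypothesis, or by the degenerate case,
$\|G(w\bar x)G(y)\|\le C$ for all $w\in W$. By Lemma~\ref{lap},
$$
G(x)=\sum_wA_w\,G(w\bar x),
$$
where the $A_w$ are Laplace transforms of measures of bounded mass on
$B_{Cs}$. Hence the pairs $(s,\chi_s^\flat A_w)$ are localized in $B_2$.
Lemma~\ref{trans}(b) with $P=R$ gives $\|\chi_s^\flat A_wG(z')\|\le C$ for all
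$z'$. Integrating against $\mu_{w\bar x,y}$ we obtain
$$
\|\chi_s^\flat G(x)G(y)\|\le C\sum_w\|\mu_{w\bar x,y}\|\le C .
$$
This completes both inductions, and so the proofs of Theorems~\ref{main}
and~\ref{horn}.
\end{proof}

\section{Applications}

\subsection{Translations and convolution}
For $f,g\in C_c^\infty(\fa)$ put
$$
f*g(y)=\int f(-x)\,\tau_xg(y)\,\omega(x)\dd x ,
$$
so that $\cH(f*g)=\cH f\,\cH g$.

\begin{coro}\label{young}
Under Assumption~\ref{as}, $\sup_x\|\tau_x\|_{L^p\to L^p}\le C$ for
$1\le p\le\infty$. If $1\le p,q,r\le\infty$ and $1+1/r=1/p+1/q$, then
$$
\|f*g\|_{L^r}\le C\|f\|_{L^p}\|g\|_{L^q}.
$$
In particular $L^1$, with an equivalent norm, is a commutative Banach algebra.
\end{coro}

\begin{proof}
For $p=\infty$ the first bound is Theorem~\ref{main}. By (\ref{defmu}),
$$
\int\tau_xf(y)\,g(-y)\,\omega(y)\dd y=\int\cH f\,\cH g\,G(x)\,\nu ,
$$
which is symmetric in $f$ and $g$. So the case $p=1$ follows by duality, and
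the other cases by interpolation. Since $\tau_xg(y)=\tau_yg(x)$, we get
$L^1*L^q\subset L^q$ and $L^{q'}*L^q\subset L^\infty$. We interpolate once
more.
\end{proof}

\subsection{The Kunze--Stein phenomenon}
In rank one the following statement is due to \cite{FK} and \cite{AAS}.

\begin{coro}\label{ks}
Suppose that $R$ spans $\fa$ and $k>0$. If $1\le p<q\le2$, then
$$
\|f*g\|_{L^q}\le C_{p,q}\|f\|_{L^p}\|g\|_{L^q}.
$$
\end{coro}

\begin{proof}
By Theorem~\ref{pw} and (\ref{diff}),
$\|g\|_{L^2}^2=c'\int\sum_w|S_w\cH g|^2\sigma$. By (\ref{leib}) and
(\ref{stable}), $S_w(G(x)\cH g)$ is a combination of the products
$G(w'x)S_{w''}\cH g$ with bounded coefficients. Lemma~\ref{lap} shows that
$|G_\lambda(w'x)|\le|W|F_0(x)$ for $\lambda\in i\fa$. Hence
$\|\tau_x\|_{L^2\to L^2}\le CF_0(x)$.

By \cite{Sc}, $F_0(x)\le C(1+|x|)^Ce^{-\rho(x^+)}$, so $F_0\in L^t$ for every
$t>2$. It follows that $L^{p_0}*L^2\subset L^2$ for $1\le p_0<2$. Bilinear
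interpolation with $L^1*L^1\subset L^1$ gives the whole range.
\end{proof}

\end{document}
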